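# The guts of an essential lamination bound hyperbolic volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gabai and Kazez proved that a closed atoroidal 3-manifold with a genuine lamination has word hyperbolic fundamental group. By Perelman's work such a manifold is hyperbolic. We prove a sharp quantitative strengthening: its volume is at least the volume of the acylindrical part of the guts of the lamination. This extends the Agol–Storm–Thurston inequality from compact surfaces to all essential laminations. We also bound the number of solid torus guts by a universal multiple of the volume.

## 1. Introduction

Throughout, $M$ is a closed, connected, oriented, atoroidal 3-manifold and $\lambda\subset M$ is an essential lamination [GO]. We thicken isolated leaves to $I$-bundles of leaves, which does not change the closed complementary regions. The lamination is *genuine* if some closed complementary region is not an $I$-bundle.

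Let $V$ be a closed complementary region. A properly embedded annulus in $V$ is *essential* if it is $\pi_1$-injective and its spanning arc is not homotopic rel endpoints into $\partial V$. A *piece* is a compact connected codimension-zero submanifold $P\subset V$ whose frontier $\partial_vP$ is a possibly empty union of essential annuli. We write $\partial_hP=P\cap\partial V$.

* A piece is *hyperbolic* if $P\setminus\partial_vP$ has a complete finite-volume hyperbolic metric with totally geodesic boundary. We write $\operatorname{Vol}(P)$ for the volume of this metric.
* A piece is a *binding* if it is a solid torus whose meridian crosses $\partial_vP$ essentially $k\ge3$ times.

By characteristic submanifold theory and Thurston's hyperbolization theorem, $V$ decomposes along essential annuli into $I$-bundles, bindings and hyperbolic pieces. So $\lambda$ is genuine exactly when a binding or a hyperbolic piece occurs, and each component of the guts in the sense of [GK] contains one. Write $\operatorname{Guts}_{\rm hyp}(\lambda)$ for the union of the hyperbolic pieces of this decomposition. Let $\nu_3=1.01\ldots$ and $\nu_8=3.66\ldots$ be the volumes of the regular ideal tetrahedron and octahedron.

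### Previous results

Gabai and Kazez [GK] proved that $\pi_1M$ is word hyperbolic if $\lambda$ is genuine. Their stated goal was to make precise the idea that the guts force negative curvature. Perelman's geometrization theorem [P] shows that $M$ is hyperbolic, and we use this throughout. What remains is the quantitative question of how much hyperbolic geometry the guts force. The best results I know are these.

* If $\lambda$ is a **compact surface**, Agol, Storm and Thurston [AST] proved
$$\operatorname{Vol}(M)\ge\operatorname{Vol}(\operatorname{Guts}_{\rm hyp})\ge\nu_8|\chi(\operatorname{Guts}_{\rm hyp})|.$$
* If $\lambda$ is **tight**, meaning that its leaf space is Hausdorff, Kuessner [K] proved the weaker inequality $\operatorname{Vol}(M)\ge2\nu_3|\chi(\operatorname{Guts}_{\rm hyp})|$. This extends work of Agol [A]; see also [CD, §9]. Kuessner also treats one-sided branching. For general $\lambda$ his theorem bounds a norm depending on $\lambda$, rather than the volume.
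* Gabai's normal form theorem [G] bounds the number of gut components for each fixed $M$. Li [L] recently used it to show that a fixed $M$ contains only finitely many links of singular orbits of pseudo-Anosov flows, up to isotopy. These results give no bound in terms of volume.

### New results

**Theorem.** *There is a universal constant $C$ with the following property. Let $\lambda$ be any essential lamination in a closed orientable atoroidal 3-manifold $M$.*

1. *If $Q_1,\dots,Q_m$ are disjoint hyperbolic pieces, then $\operatorname{Vol}(M)\ge\sum_j\operatorname{Vol}(Q_j)$. In particular,*
$$\operatorname{Vol}(M)\ \ge\ \operatorname{Vol}(\operatorname{Guts}_{\rm hyp}(\lambda))\ \ge\ \nu_8\,|\chi(\operatorname{Guts}_{\rm hyp}(\lambda))|.$$
2. *Every family of disjoint bindings has at most $C\operatorname{Vol}(M)$ members.*

The last inequality in (1) is Miyamoto's [Miy]. The first is sharp, since equality holds when $\lambda$ is a closed totally geodesic surface. Compared with [K], part (1) removes every hypothesis on the leaf space, raises the constant from $2.02\ldots$ to $3.66\ldots$, and bounds the full volume of the guts.

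**Corollary.** *(a) If $\operatorname{Vol}(M)<\nu_8$, every complementary region of every essential lamination in $M$ is a union of $I$-bundles and solid tori.*

*(b) The guts of $\lambda$ have at most $(C+1/\nu_8)\operatorname{Vol}(M)$ components.*

*(c) A pseudo-Anosov flow on $M$ has at most $C\operatorname{Vol}(M)$ singular orbits.*

Parts (a) and (b) are immediate. For (c), split open the stable foliation. The result is an essential lamination with a binding for each singular orbit [C, §6.6].

The linear order in (2) and (c) is optimal. Take a pseudo-Anosov mapping torus with $b_1\ge2$ and a surjection $\pi_1M\to\mathbb Z$ that kills a singular orbit. That orbit has $n$ lifts in the $n$-fold cyclic cover.

### Method

The proof in [AST] makes the surface minimal, cuts along it, doubles, and applies Perelman's volume inequality. A general lamination has no finite total area to minimize, and we do not isotope it to be minimal. Instead, a fixed point theorem gives area-minimizing sets in $\mathbb H^3$ which satisfy the same disjointness and covering relations as the half-spaces bounded by leaves (§4). We extend the doubling argument to the noncompact regions between these sets (§5). A cocycle constructed in §2 shows that these regions map to the guts with degree one (§6).

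The use of consistent choices of half-spaces follows Sageev [Sa]. Summing cocycles over the vertices of a tree is an idea of Gromov, developed in [B+]. The tree-valued maps in §4 are in the spirit of Gromov–Schoen [GS], although our actions preserve no metric.

## 2. Cocycles that detect the pieces

Write $M=\mathbb H^3/\Gamma$. A subscript on $\Gamma$ denotes a stabilizer. Fix a nonempty finite family of disjoint pieces, either all hyperbolic or all bindings.

We use the following standard facts from [GO]. The leaves of the lifted lamination $\tilde\lambda$ are properly embedded planes. The closure of a component of $\mathbb H^3\setminus\tilde\lambda$ is a contractible submanifold bounded by leaves, and it covers a closed complementary region. Sufficiently short transversals are efficient, so they meet each leaf of $\tilde\lambda$ at most once. Hence every point has arbitrarily small connected neighbourhoods that meet each lifted region in a connected set.

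### Addresses

Let $\mathcal V$ be the set of lifts of the closed complementary regions that contain our pieces. For $v\in\mathcal V$, let $D_v$ be the set of closures of components of $\mathbb H^3\setminus v$. We call these *half-spaces*. Each $H\in D_v$ is bounded by one leaf $\partial H\subset\partial v$. The set $\mathcal H=\bigsqcup_vD_v$ is countable.

For $v\ne v'$, let $[v,v']\in D_v$ be the half-space containing $v'$. The closure of its complement is connected, contains $v$ and misses $v'$. Therefore
$$[v,v']\cup[v',v]=\mathbb H^3.\tag{2.1}$$

An *address* is a family $\omega=(\omega_v)_{v\in\mathcal V}$, with $\omega_v\in D_v$, such that
$$\omega_v=[v,v']\quad\text{or}\quad\omega_{v'}=[v',v]\qquad\text{whenever }v\ne v'.\tag{2.2}$$
Let $\Omega$ be the $\Gamma$-set of addresses.

**Lemma 2.1.** *Three addresses take three distinct values at no more than one $v$.*

*Proof.* Suppose they take distinct values at $v$, and let $v'\ne v$. Two of these values differ from $[v,v']$. By (2.2), the two corresponding addresses agree at $v'$. ∎

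### Labels

Let $v$ cover $V$, and let $R\subset V$ be the closure of the complement of the pieces. Call the lifts of the frontier annuli *strips*. They cut $v$ into simply connected *blocks*, each of which is a lifted piece or an *$R$-block*. The dual graph $\mathcal T_v$ is a bipartite tree.

Since the annuli are essential, a leaf contains at most one of the two boundary lines of a strip. It follows that each leaf of $\partial v$ meets each block in a connected set. The blocks and strips that it meets form a subtree of $\mathcal T_v$.

Let $p\subset v$ be a lifted piece. Its *faces* are the components of $p\cap\partial v$, and they are contractible. Let $G_p$ be the graph with a vertex for each face and an edge for each strip in $\partial p$. The collapse map $\partial p\to G_p$ is a homotopy equivalence.

For a binding, $G_p$ is a cycle of length $k\ge3$, on which $\Gamma_p$ acts by rotations.

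For a hyperbolic piece, consider the hyperbolic structure of the piece itself. The faces are disjoint geodesic planes. The strips correspond to the parabolic fixed points, and exactly two of the planes are tangent at each such point. Disjoint planes share at most one ideal point. This gives:

**(2.3)** *The graph $G_p$ has no loops or multiple edges. A nontrivial element of $\Gamma_p$ preserves at most one edge, and preserves one exactly when it is parabolic. A parabolic element preserves exactly two vertices, the ends of its edge. A loxodromic element preserves at most one vertex.*

For $H\in D_v$, define the *label* $\pi_p(H)\in G_p$ as follows. If $\partial H$ meets $p$, the label is the vertex $\partial H\cap p$. Otherwise it is the midpoint of the edge whose strip separates $\partial H$ from $p$.

Call a set of labels *short* if it is a single vertex or lies in one closed edge. Then:

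**(2.4)** *Leaves that all meet the closed part of $v$ beyond one strip of $p$ have a short set of labels at $p$.*

In particular, finitely many leaves have short labels at all but finitely many $p$. Indeed, choose a block meeting each leaf, and apply (2.4) outside the finite subtree spanned by these blocks.

Choose functions $\ell_v:v\to D_v$, equivariantly, such that the leaf $\partial\ell_v(x)$ meets every block containing $x$, and $\ell_v(x)=H$ for $x\in\partial H$. No continuity is required.

### Cocycles

A cocycle on a set means a function of $(d+1)$-tuples satisfying the homogeneous cocycle identity. Let $c$ be an equivariant cocycle on a set, and let $a$ be an equivariant function to that set from a regular cover of a space $Y$. Evaluating on the vertices of lifted simplices gives a singular cocycle $a^*c$ on $Y$. For two such functions $a,b$, the difference $b^*c-a^*c$ is the coboundary of the *prism cochain*
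$$(x_0,\dots,x_{d-1})\longmapsto\sum_i(-1)^ic(ax_0,\dots,ax_i,bx_i,\dots,bx_{d-1}).\tag{2.5}$$
We compute relative cohomology using cochains that vanish on all sufficiently small simplices in the subspace.

Put $d=3$ for hyperbolic pieces and $d=2$ for bindings.

**Lemma 2.2.** *Let $p\subset v$ be a lift of $P$. There is a $\Gamma_p$-invariant alternating real $d$-cocycle $c_p$ on the set of labels, vanishing on short tuples, such that $(\pi_p\ell_v)^*c_p$ is nonzero in $H^d(P,\partial P;\mathbb R)$. If $d=3$, we can take its value on $[P,\partial P]$ to be $1$.*

*Proof.* The labels are locally short on $\partial p$, so the relative class will be defined.

For a binding, identify $G_p$ with a round circle divided into equal edges. Let $\angle(a,b)\in(-\pi,\pi)$ be the signed angle, taken to be $0$ for antipodal points. Set
$$c_p(a,b,c)=\angle(a,b)+\angle(b,c)+\angle(c,a).$$
This vanishes on triples in an open semicircle. Its pullback takes the value $\pm2\pi$ on a meridian disc.

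For a hyperbolic piece, let $\Delta$ be the full simplicial complex on the vertices of $G_p$. Cover $\partial p$ by the interiors of the faces and by thin invariant neighbourhoods of the strips. Let $C'$ be the complex of singular chains subordinate to this cover. On $p$ all labels are vertices, so $\pi_p\ell_v$ induces an equivariant map
$$C_*(p)/C'\longrightarrow C_*(\Delta,G_p)$$
to oriented simplicial chains.

Both $p$ and $\Delta$ are contractible. The map $C'\to C_*(G_p)$ is a homology isomorphism, because it shares an acyclic carrier with the collapse map. So the displayed map is a homology isomorphism.

Since $\Gamma_p$ is torsion-free, (2.3) shows that simplices of $\Delta$ outside $G_p$ have trivial stabilizers. Both complexes are therefore free over the group ring, and the map is an equivariant chain homotopy equivalence. Hence the class dual to $[P,\partial P]$ is the pullback of an invariant cocycle $c_p$ on $\Delta$. Extend $c_p$ to all labels by replacing each midpoint with an equivariantly chosen endpoint of its edge. ∎

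Choose the $c_p$ equivariantly under $\Gamma$. Let $\mathcal O_P$ be the set of lifts of $P$, and let $v(p)$ be the region containing $p$. Define
$$z_P(\omega^0,\dots,\omega^d)=\sum_{p\in\mathcal O_P}c_p\big(\pi_p\omega^0_{v(p)},\dots,\pi_p\omega^d_{v(p)}\big)\,p\ \in\ \mathbb R[\mathcal O_P].$$
The sum is finite by Lemma 2.1 and (2.4). Thus $z_P$ is an equivariant cocycle on $\Omega$. Let $\bar z_P$ be the real cocycle obtained by adding its coefficients.

**Proposition 2.3.** *For every equivariant function $\omega:\mathbb H^3\to\Omega$, the class of $\omega^*z_P$ in $H^d(M;\mathbb R[\mathcal O_P])$ is nonzero. If $P$ is hyperbolic, then $\langle\omega^*\bar z_P,[M]\rangle=1$.*

*Proof.* By (2.5) it suffices to treat one $\omega$. Set $\omega_v(x)=H$ for $x\in H\in D_v$, and $\omega_v(x)=\ell_v(x)$ for $x\in v$. By (2.1), $\omega(x)$ is an address.

Let $U$ be a small connected neighbourhood of a point $x$. Choose it to meet each region in a connected set, and to meet no lifted piece except one containing $x$. Consider a lifted piece $p\subset v$ that misses $U$. If $U\cap v=\emptyset$, then $\omega_v$ is constant on $U$. Otherwise $U\cap v$ lies beyond one strip of $p$, and (2.4) applies to all values of $\omega_v$ on $U$. In both cases the labels at $p$ are short on $U$. Similarly, if $x\in\partial p$, the labels at $p$ are short on $U\setminus\operatorname{int}p$.

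So $\omega^*z_P$ vanishes on small simplices in $M\setminus\operatorname{int}P$, and on small simplices in $P$ it is the cocycle of Lemma 2.2. This proves the second assertion.

For the first, Poincaré duality and Shapiro's lemma give
$$H^d(M;\mathbb R[\mathcal O_P])\cong H_{3-d}(\mathbb H^3/\Gamma_p;\mathbb R).$$
Our class corresponds to the image of a nonzero element of $H_{3-d}(P;\mathbb R)$. This image is nonzero because $P\to\mathbb H^3/\Gamma_p$ is a homotopy equivalence. ∎

## 3. A dendrite, and the proof of part (2)

For each $H\in D_v$, choose a product region $\partial H\times[0,1]$ in the interior of $v$, parallel to $\partial H$. Make these regions disjoint and equivariant. Let $\theta_H:\mathbb H^3\to[0,1]$ be the product coordinate, extended continuously by $1$ on the side containing $H$ and by $0$ on the other side.

For finite $\mathcal F\subset\mathcal H$, the image of $(\theta_H)_{H\in\mathcal F}$ is a finite tree $T_{\mathcal F}$ with one edge for each $H$. Forgetting a coordinate collapses an edge. Put
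$$T=\varprojlim T_{\mathcal F}\subset[0,1]^{\mathcal H}.$$
An inverse limit of a sequence of finite trees with monotone bonding maps is a *dendrite*: a locally connected metric continuum containing no circle [N, Ch. X]. Dendrites are uniquely arcwise connected compact absolute retracts. In particular, they have the fixed point property.

The group $\Gamma$ acts on $T$ by permuting coordinates. The following properties pass from the finite trees to $T$. The last one uses (2.1).

* **(T1)** For $H\in\mathcal H$ and $0<t<1$, exactly one $\xi\in T$ has $\xi_H=t$.
* **(T2)** $\min(\xi_H,\xi_{H'})=0$ for distinct $H,H'\in D_v$.
* **(T3)** $\max(\xi_{[v,v']},\xi_{[v',v]})=1$ for $v\ne v'$.

*Proof of Theorem (2).* Let the chosen pieces be bindings. A *generalized address* satisfies (2.2), but $\omega_v$ may also be a vertex or an end of $\mathcal T_v$. The label at $p$ of a vertex or end is the midpoint of the edge of $G_p$ whose strip leads towards it. This is defined except for the vertex $p$ itself. Lemma 2.1 holds for generalized addresses, with the same proof.

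*Claim A. Every $g\in\Gamma$ fixes a generalized address.*

Let $\xi\in T$ be fixed by $g$. Put $\omega_v=H$ whenever $H\in D_v$ and $\xi_H>0$. By (T2) and (T3), this defines $\omega_v$ for all but at most one $v$, and (2.2) holds however the remaining value is chosen. If an exceptional $v$ exists, then $g$ preserves it. It acts on $\mathcal T_v$ without inversions, so it fixes a vertex or an end. Take that vertex or end as $\omega_v$.

*Claim B. On the labels of three generalized addresses, $c_p$ is defined and nonzero for at most $13$ lifted bindings $p$.*

By Lemma 2.1 we need consider only one $v$, at which the three values are distinct. Represent each leaf among them by a vertex of its subtree in $\mathcal T_v$. The resulting three vertices or ends span a possibly degenerate tripod. At any $p$ off the tripod, the labels are short.

Exclude the centre of the tripod and the three representatives. At every other $p$ on the tripod, the tripod passes through two strips $s,s'$. The subtree of a leaf meets the tripod in a subtree, so that leaf meets exactly one of $s,s'$ for at most three such $p$. We have now excluded at most $4+9$ bindings.

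At each remaining $p$, every label is the midpoint of $s$, the midpoint of $s'$, or a common vertex of $s$ and $s'$. Either two labels agree, or all three lie in an arc of angle $2\pi/k<\pi$. In both cases $c_p=0$. This proves Claim B.

By the theorem of Jørgensen and Thurston [KR], some possibly empty link in $M$ has an exterior $M_0$ with a simplicial triangulation by $t\le K\operatorname{Vol}(M)$ tetrahedra, where $K$ is universal. There are at most $4t$ triangles in $M_0$, and at most $4t$ complementary solid tori. Extend the triangulation over these solid tori.

Each lift of one of these solid tori has cyclic stabilizer. By Claim A there is an equivariant function $\omega$ from $\mathbb H^3$ to generalized addresses that is constant on each such closed lift and takes values in $\Omega$ elsewhere. Each solid torus makes labels undefined for the lifts of at most one binding. Discard those bindings.

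Let $B$ be a remaining binding. By Claim B, the formula for $z_B$ still gives finite sums. By (2.5) and Proposition 2.3, the class of $\omega^*z_B$ is nonzero. So this cocycle is nonzero on some triangle. That triangle lies in $M_0$, since $\omega$ is constant on the lifted solid tori. By Claim B, each triangle serves at most $13$ bindings. The total number of bindings is therefore at most
$$13\cdot4t+4t\le56K\operatorname{Vol}(M).\qquad∎$$

## 4. Area-minimizing half-spaces

Call $E\subset\mathbb H^3$ *minimizing* if it has locally finite perimeter and no compactly supported change reduces its perimeter. We allow $E=\emptyset$ and $E=\mathbb H^3$. For the standard theory see [Mag, Si]. A minimizing set has a canonical open representative, whose boundary is a smooth properly embedded minimal surface.

**Proposition 4.1.** *There are open minimizing sets $E_H$, for $H\in\mathcal H$, such that*

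1. *$E_{gH}=gE_H$ for all $g\in\Gamma$;*
2. *$E_H\cap E_{H'}=\emptyset$ for distinct $H,H'\in D_v$;*
3. *$\overline E_{[v,v']}\cup\overline E_{[v',v]}=\mathbb H^3$ for $v\ne v'$.*

*Proof.* Enumerate as $\Pi_1,\Pi_2,\dots$ the finite unions of compact simplices with rational vertices in the Klein model. Every bounded set of finite perimeter is an $L^1$ limit of such polyhedra, with convergence of perimeters.

Fix $n$. Partition $\mathbb H^3$ into *cells* by overlaying all $\Gamma$-translates of a Dirichlet domain and of $\Pi_1,\dots,\Pi_n$. Join two cells by an edge $e$ if their common boundary has area $a_e>0$. This gives a locally finite graph on which $\Gamma$ acts freely with finite quotient.

For disjoint sets of cells $A,B$, write $a(A,B)$ for the total weight of the edges between them. We use the same notation for other edge weights. The perimeter of a finite union of cells $A$ is $a(A,A^c)$.

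*Step 1: a fixed point.* Equivariant maps $f$ from cells to $T$ form a finite power $T^N$. Choose a metric $\rho$ on $T$ and an integer $k\ge1$. For one edge $e=xy$ in each orbit, put
$$\tau_e(f)=a_e\min\{1,\ k\rho(f(x),f(y))\},$$
and give its translates the same weight. Each $\tau_e$ is continuous in $f$. It vanishes exactly when $f$ takes the same value at both ends of $e$.

Let $\operatorname{Med}_x(f)$ be the set of $\xi\in T$ such that every component $U$ of $T\setminus\{\xi\}$ satisfies
$$\sum_{y:\,f(y)\in U}\tau_{xy}(f)\le\frac12\sum_y\tau_{xy}(f).$$
If all the weights at $x$ vanish, this set is $T$. Otherwise it is the usual set of weighted medians in the finite tree spanned by the points of positive weight, so it is a point or an arc.

The graph of $\operatorname{Med}_x$ is closed. Indeed, suppose a component $U$ violates the inequality. By local connectedness, the points $f(y)\in U$ lie in the interior of a subcontinuum of $U$. The violation therefore persists under small changes of $(f,\xi)$.

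The Eilenberg–Montgomery theorem [EM] says that a set-valued self-map of a compact absolute retract has a fixed point if its graph is closed and its values are nonempty and acyclic. Apply it to the product of the maps $\operatorname{Med}_x$ over orbit representatives. We obtain an equivariant $f_k$ with $f_k(x)\in\operatorname{Med}_x(f_k)$ for every cell $x$.

Pass to a subsequence with $f_k\to f$. Choose $t\in(0,1)$ different from all the countably many coordinates of the points $f_k(x)$ and $f(x)$.

*Step 2: a cut inequality.* Fix $H$, and let $o\in T$ be the unique point with $o_H=t$. Let $S$ be either $\{x:f_k(x)_H>t\}$ or its complement. Let $A\subset S$ be finite.

For $x\in A$, call an edge $xy$ *inward at $x$* if $f_k(y)$ lies in the component of $T\setminus\{f_k(x)\}$ that contains $o$. We make three observations.

* At each $x\in A$, the inward edges have total $\tau$-weight at most that of the other edges. This is the median condition.
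* Every edge from $x\in A$ to $S^c$ is inward at $x$, by (T1).
* An edge $xy$ of positive weight inside $A$ is inward at one end at least. If it is not inward at $x$, then $f_k(x)$ lies on the arc from $f_k(y)$ to $o$, so it is inward at $y$.

Sum "inward weight minus other weight" over $x\in A$. The total is nonpositive, and the edges inside $A$ contribute nonnegatively. Hence
$$\tau(A,S^c)\le\tau(A,S\setminus A)\le a(A,S\setminus A).$$

Now let $k\to\infty$. Each cell eventually lies on the side determined by $f$. Each edge whose ends have different $f$-values eventually has $\tau_e=a_e$. Let $E_H^n$ be the union of the cells with $f(x)_H>t$. For $S=E_H^n$ or its complement, we obtain
$$a(A,S^c)\le a(A,S\setminus A)\qquad\text{for all finite }A\subset S.$$

Let $\Pi$ be a finite union of cells, and take $A=\Pi\cap S$. Then
$$\operatorname{Per}(\Pi\setminus S)=a(\Pi\setminus S,A)+a(\Pi\setminus S,\Pi^c)\le a(A,\Pi^c)+a(\Pi\setminus S,\Pi^c)=\operatorname{Per}(\Pi).$$
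Thus $E=E_H^n$ satisfies
$$\operatorname{Per}(\Pi\cap E)\le\operatorname{Per}(\Pi),\qquad\operatorname{Per}(\Pi\setminus E)\le\operatorname{Per}(\Pi)\tag{4.1}$$
for $\Pi=\Pi_1,\dots,\Pi_n$. By equivariance, (T2) and (T3), the sets $E_H^n$ satisfy (1)–(3) up to null sets, with no closures needed in (3).

*Step 3: the limit.* By (4.1), the perimeters of the $E_H^n$ are locally bounded as $n\to\infty$. Along a diagonal subsequence, $E_H^n\to E_H$ in $L^1_{\rm loc}$ for every $H$. The three relations persist up to null sets. By lower semicontinuity, $E=E_H$ satisfies (4.1) for every $\Pi_i$, and hence for every bounded set $\Pi$ of finite perimeter.

Let $F$ differ from $E$ only in a compact subset of an open ball $B$. Apply the first inequality of (4.1) to $(E\cup F)\cap B$, and the second to $B\setminus(E\cap F)$. The contributions from $\partial B$ cancel, leaving
$$\operatorname{Per}(E;B)\le\operatorname{Per}(E\cup F;B),\qquad\operatorname{Per}(E;B)\le\operatorname{Per}(E\cap F;B).$$
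The right sides add up to at most $\operatorname{Per}(E;B)+\operatorname{Per}(F;B)$. So $E$ is minimizing. The open representatives satisfy (1)–(3) exactly. ∎

## 5. The regions between the minimal surfaces

We use the standard uniform regularity of minimizing sets. There is a universal $r_0>0$ such that the signed distance to the boundary of any minimizing set in $\mathbb H^3$ is smooth within distance $r_0$ of that boundary, with universal bounds on each derivative. This follows from the compactness and regularity theorems for minimizing boundaries [Si] and the homogeneity of $\mathbb H^3$.

In particular, every point of $\overline E_H$ lies in a closed ball of radius $r_0/2$ whose interior is in $E_H$. For fixed $v$, the disjoint sets $E_H$, $H\in D_v$, therefore form a locally finite family. Three balls with disjoint interiors cannot share a boundary point. By compactness, there is a universal $r_1>0$ such that:

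**(5.1)** *No point is within distance $r_1$ of three of the sets $E_H$, $H\in D_v$.*

Put
$$W_v=\mathbb H^3\setminus\bigcup_{H\in D_v}\overline E_H.$$
If two of the boundaries $\partial E_H$ touch, they share a component, by the maximum principle. So $\overline W_v$ is a smooth submanifold whose boundary consists of the unshared components.

If $v$ covers $V$, put $Y_V=\overline W_v/\Gamma_v$. By Proposition 4.1(3), the sets $W_v$ are pairwise disjoint. The interiors of the $Y_V$ therefore embed disjointly in $M$, and
$$\sum_V\operatorname{Vol}(Y_V)\le\operatorname{Vol}(M).\tag{5.2}$$

For $r>0$, let $K_v(r)$ be the set of points at distance at least $r$ from every $E_H$, $H\in D_v$. Then $K_v(r)/\Gamma_v$ is compact. Indeed, it is closed in $\mathbb H^3/\Gamma_v$, and it is totally bounded because $Y_V$ has finite volume and $M$ has positive injectivity radius.

### The thin part

Fix $v$ and write $Y=Y_V$. In this section, implied constants are universal unless stated otherwise.

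Let $d,d'$ be the signed distances to $\partial E_H,\partial E_{H'}$, for distinct $H,H'\in D_v$, taken positive outside these sets. Where both are sufficiently small, the disjoint interior balls force their gradients to be nearly opposite. There $\{d=d'\}$ is a smooth *mid-surface* of uniformly bounded geometry.

Use Fermi coordinates $(x,t)$ over a disc of universal radius in the mid-surface. The hyperbolic metric is $g=dt^2+g_t$. The two boundaries are graphs $t=a(x)$ and $t=-b(x)$ with bounded derivatives. Their difference $u=a+b$ is nonnegative. As a difference of two solutions of the minimal surface equation, it solves a linear uniformly elliptic equation whose coefficients have bounded derivatives. The Harnack inequality and Schauder estimates give $|\nabla^ju|\le C_ju$.

The fundamental theorem of calculus gives $d(x,0)=a\mu$ and $d'(x,0)=b\mu'$, where $\mu,\mu'$ are close to $1$ and have bounded derivatives. Since $d=d'$ at $t=0$, we have $a=u\mu'/(\mu+\mu')$. Therefore
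$$|\nabla^ju|+|\nabla^ja|+|\nabla^jb|\le C_ju\qquad(j\ge0).\tag{5.3}$$

Fix a sufficiently small universal $\delta_1<r_1/10$. Let $\Sigma\subset Y$ be the image of the parts of the mid-surfaces where $0<u<\delta_1$. By (5.1), the pair $\{H,H'\}$ is locally unique there. For $\delta\le\delta_1$, the normal segments $-b\le t\le a$ over $\{u<\delta\}\subset\Sigma$ form an embedded $I$-bundle $J_\delta$, which is open in $Y$.

The set $Y\setminus J_\delta$ is compact. To see this, start at one of its points close to the boundary, and move normally away from the boundary to distance $\delta/10$. The new point is at least $\delta/20$ from every other $E_{H'}$, since otherwise the starting point would lie in $J_\delta$. So $Y\setminus J_\delta$ is a closed set within bounded distance of $K_v(\delta/20)/\Gamma_v$.

Since $Y$ has finite volume and $\bigcap_\delta J_\delta=\emptyset$, we also have
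$$\int_{\{u<\delta\}}u\,dA=O(\operatorname{Vol}J_\delta)\longrightarrow0\qquad(\delta\to0).\tag{5.4}$$

For a regular value $\delta<\delta_1/7$ of $u$, put $X_\delta=Y\setminus J_\delta$. Its horizontal boundary is $\partial_hX_\delta=X_\delta\cap\partial Y$. Its vertical boundary $\partial_vX_\delta$ is the $I$-bundle over $\{u=\delta\}$. This surface is two-sided in an orientable manifold, so it consists of annuli. Let $N_\delta$ be the double of $X_\delta$ along $\partial_hX_\delta$. It is compact, and its boundary consists of tori.

### The volume estimate

Write $\|\cdot\|$ for simplicial volume, relative to the boundary and summed over components. We use three known results.

* **Perelman** ([P]; see [AST, §3]). A closed orientable 3-manifold $Z$ with $\operatorname{Scal}\ge-6$ has volume at least $\nu_3\|Z\|$.
* **Miao** ([Mia, Prop. 3.1]; see [AST, §4]). The doubled metric on the double of a compact manifold with minimal boundary is a uniform limit of smooth metrics. These agree with it outside shrinking neighbourhoods of the seam, and their scalar curvatures are uniformly bounded below.
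* **Gromov** (see [B+, Thm. 3]). Simplicial volume is subadditive under gluing along tori, and additive under doubling along tori. The tori need not be incompressible. In particular, Dehn filling does not increase simplicial volume.

Let $\operatorname{Scal}_-=\max(0,-\operatorname{Scal})$.

**Lemma 5.1.** *If $X$ is a compact orientable Riemannian 3-manifold with minimal boundary and double $DX$, then*
$$2\int_X\operatorname{Scal}_-^{3/2}\ge6^{3/2}\nu_3\|DX\|.$$

*Proof.* Let $(Z,g)$ be closed and connected with $\|Z\|>0$. By the solution of the Yamabe problem [LP], some metric $f^4g$ has constant scalar curvature. Perelman's inequality and rescaling show that the constant is negative, so we take it to be $-6$. Then
$$6\int f^6=-\int\big(8|\nabla f|^2+\operatorname{Scal}f^2\big)\le\Big(\int\operatorname{Scal}_-^{3/2}\Big)^{2/3}\Big(\int f^6\Big)^{1/3}.$$
Since $\int f^6\ge\nu_3\|Z\|$, we get $\int_Z\operatorname{Scal}_-^{3/2}\ge6^{3/2}\nu_3\|Z\|$. Apply this to Miao's metrics on the components of $DX$ and pass to the limit. ∎

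**Proposition 5.2.** $\displaystyle\limsup_{\delta\to0}\nu_3\|N_\delta\|\le2\operatorname{Vol}(Y)$, *where $\delta$ runs through regular values of $u$.*

*Proof.* We change the metric on $X_\delta\cap J_{6\delta}$ in three steps. Write $t=-b+su$ with $s\in[0,1]$. The coordinate $s$ is defined up to $s\mapsto1-s$, and each construction below respects this symmetry. By (5.3), a fixed cutoff function of $u/\delta$ has derivatives bounded independently of $\delta$.

*Step 1: passing to a warped product.* Let $g'=g_0+u^2ds^2$. For this metric the horizontal boundary is totally geodesic. Put $\hat g=\chi g+(1-\chi)g'$, where $\chi$ is a cutoff function of $u/\delta$ equal to $1$ for $u\ge5\delta$ and to $0$ for $u\le4\delta$.

Near a point $x_0$, put $u_0=u(x_0)$, $w=u/u_0$ and $z=u_0s$. Then $t=-b+zw$. By (5.3), in the coordinates $(x,z)$ the metrics $g,g',\hat g$ are uniformly positive definite and have bounded derivatives. So $\hat g$ has bounded curvature.

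Along $z=0$ we have
$$g=(w\,dz-db)^2+g_{-b},\qquad g'=w^2dz^2+g_0.$$
These differ by $O(u_0)$, together with their $x$-derivatives.

Any metric can be written as $L^2dz^2+\gamma_{ij}(dx^i+\beta^idz)(dx^j+\beta^jdz)$. Up to sign, the mean curvature of a level set of $z$ is then
$$\frac1{2L}\operatorname{tr}_\gamma(\partial_z\gamma-\mathcal L_\beta\gamma).$$
At $z=0$, each of our three metrics has $L=w+O(u_0)$, $\gamma=g_0+O(u_0)$ and $\beta=O(u_0)$. So the mean curvature is
$$\frac1{2w}\operatorname{tr}_{g_0}\partial_z\gamma+O(u_0),$$
and the error bound also holds for $x$-derivatives.

The main term is linear in the metric, and $\chi$ does not depend on $z$. The mean curvature vanishes for both $g$ and $g'$. It is therefore $O(u_0)$ in $C^2$ for $\hat g$. By symmetry the same holds at $s=1$.

Let $h_i(x)$ be the mean curvature of $\{s=i\}$ for $\hat g$, with respect to the outward unit normal $\mathbf n$. It is supported in $4\delta\le u\le5\delta$. Put
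$$\alpha_i=\frac{h_i}{2|\nabla s|}\bigg|_{s=i},\qquad\varphi=\alpha_0\,s(1-s)^2+\alpha_1\,s^2(1-s).$$
Then $h_i+2\partial_{\mathbf n}\varphi=0$, so the horizontal boundary is minimal for $e^{2\varphi}\hat g$.

Since $|\nabla s|=|\nabla z|/u_0$, we have $\alpha_i=O(u_0^2)$ in $C^2$. Hence $\varphi$ is bounded in $C^2$ in the coordinates $(x,z)$. On $4\delta\le u\le5\delta$, the metric $e^{2\varphi}\hat g$ thus has bounded scalar curvature and volume element $O(u)\,dA\,ds$.

*Step 2: shrinking the fibres.* Let $\eta$ be a cutoff function of $u/\delta$ equal to $1$ for $u\ge3\delta$ and to $0$ for $u\le2\delta$. For $0<\sigma<1$, put $\psi=\eta+\sigma(1-\eta)$. On $u\le4\delta$, replace $g'$ with
$$g_0+f^2ds^2,\qquad f=u\psi^4.$$
The horizontal boundary remains totally geodesic. The scalar curvature is $\operatorname{Scal}(g_0)-2\Delta f/f=O(\psi^{-2})$. Therefore, uniformly in $\sigma$,
$$\operatorname{Scal}_-^{3/2}\,d\mathrm{vol}=O(\psi^{-3})\,u\psi^4\,dA\,ds=O(u)\,dA\,ds.$$

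*Step 3: a product near the vertical boundary.* Over the compact surface $\{\delta\le u\le2\delta\}$, the metric is $g_0+\sigma^8u^2ds^2$. Modify the base metric and the warping function there, independently of $\sigma$, so that near the curves $u=\delta$ the base metric is a product and the warping function is independent of the normal coordinate. On this part the scalar curvature is independent of $\sigma$, and the volume is proportional to $\sigma^4$. For small $\sigma$, depending on $\delta$, this part contributes less than $\delta$ to $\int\operatorname{Scal}_-^{3/2}$.

Outside $J_{6\delta}$ the metric is still hyperbolic. By (5.4), the new metric satisfies
$$\int_{X_\delta}\operatorname{Scal}_-^{3/2}\le6^{3/2}\operatorname{Vol}(Y)+o(1)\qquad(\delta\to0).$$
Double $X_\delta$ along its vertical boundary. The result is a smooth compact manifold $X^+$ with minimal boundary. Its double $DX^+$ is also the double of $N_\delta$, so $\|DX^+\|=2\|N_\delta\|$. Lemma 5.1 gives
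$$4\int_{X_\delta}\operatorname{Scal}_-^{3/2}\ge2\cdot6^{3/2}\nu_3\|N_\delta\|.\qquad∎$$

## 6. The degree argument, and the proof of part (1)

Now let the chosen pieces be the hyperbolic pieces $Q_j$. So far we have not shown that $Y_V$ is even nonempty. The next proposition shows that it retains the guts.

**Proposition 6.1.** *For each $V$ and each regular value $\delta<\delta_1/7$,*
$$\nu_3\|N_\delta\|\ge2\sum_{Q_j\subset V}\operatorname{Vol}(Q_j).$$

Together with (5.2) and Proposition 5.2, this gives
$$\operatorname{Vol}(M)\ge\sum_V\operatorname{Vol}(Y_V)\ge\sum_j\operatorname{Vol}(Q_j),$$
which is Theorem (1). We first record a form of the enclosing property for essential annuli.

**Lemma 6.2.** *If a nontrivial $g\in\Gamma_v$ preserves distinct $H,H'\in D_v$, then some $g$-invariant $R$-block meets both $\partial H$ and $\partial H'$.*

*Proof.* The two leaves determine $g$-invariant subtrees of $\mathcal T_v$. If $g$ fixes no vertex, both subtrees contain its axis. At a lifted piece $p$ on the axis, the two leaves then give vertices of $G_p$ joined by two edges. This contradicts (2.3).

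So $g$ has a nonempty fixed subtree, which meets both invariant subtrees. By (2.3), each fixed lifted piece has at most one fixed strip. The fixed subtree is therefore a single lifted piece $p$ or a star centred at an $R$-block.

In the first case $g$ is loxodromic for $p$ and preserves two faces, contrary to (2.3). In the second case, a $g$-invariant face of a piece in the star is adjacent to the fixed strip, again by (2.3). So both leaves meet the central $R$-block. ∎

*Proof of Proposition 6.1.* Fix a lift $v$ of $V$. Write $X=X_\delta$, and let $\tilde X$ be its preimage in $\overline W_v$. For $Q_j\subset V$, define a $\Gamma_v$-invariant cocycle on $D_v$ by
$$c_j=\sum_{p\in\mathcal O_{Q_j},\ p\subset v}\pi_p^*c_p.$$

*Step 1: addresses from the minimizing sets.* We construct an equivariant $\omega:\mathbb H^3\to\Omega$ such that, for every $v'\in\mathcal V$, the half-space $\omega_{v'}(x)$ minimizes the distance from $x$ to $E_H$ over $H\in D_{v'}$.

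Given $x$, choose $x_n\to x$ outside the null set $\bigcup_H\partial E_H$. By local finiteness and a diagonal argument, we may assume that for each $v'$ the sequence eventually stays in one $E_H$ with $H\in D_{v'}$, or eventually stays in $W_{v'}$. In the first case put $\omega_{v'}(x)=H$. In the second case choose any nearest $H$. Proposition 4.1(3), applied to the points $x_n$, gives (2.2). Do this for one $x$ in each orbit and extend equivariantly.

Suppose $\omega_{v'}$ takes three values on a ball of radius $r_1/10$ about $x$. Each of the three corresponding sets is at most $r_1/5$ farther from $x$ than the nearest set. By (5.1), the ball lies in $K_{v'}(r_1/2)$.

The sets $W_{v'}$ are disjoint. So on small simplices, $\omega^*\bar z_{Q_j}$ is supported in the image of $K_v(r_1/2)$, and there it equals $\omega_v^*c_j$. This image is a compact subset of $\operatorname{int}X\subset M$. Proposition 2.3 and excision give
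$$\langle\omega_v^*c_j,[X,\partial X]\rangle=1.\tag{6.1}$$

*Step 2: a map to $V$.* Each component of $\partial_h\tilde X$ lies in a unique $\partial E_H$ with $H\in D_v$. Call $H$ its *type*. The function $\omega_v$ equals the type on that component.

Each component of $\partial_v\tilde X$ joins two distinct types $H,H'$. By (5.1), $\omega_v$ takes only these two values near it. Its stabilizer is trivial or infinite cyclic, and preserves both $H$ and $H'$.

Whenever the stabilizer is trivial, the component is a compact annulus. Attach a 2-handle $D^2\times I$ along it, equivariantly, and regard $D^2\times\partial I$ as horizontal boundary. This gives a regular cover $\tilde X'\to X'$ with group $\Gamma_v$. Extend $\omega_v$ over each handle using only its two types, so that $\omega_v$ still equals the type on the horizontal boundary. The handles contribute nothing to the cocycle, so (6.1) holds for $X'$.

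There is an equivariant continuous map $\tilde F:\tilde X'\to v$ with these properties:

* each horizontal component of type $H$ maps into $\partial H$;
* each remaining vertical component maps into one $R$-block.

To construct it, treat the vertical components first, using the blocks supplied by Lemma 6.2. This is possible because each such block is simply connected and meets each of the two leaves in a connected invariant set. Then extend over the horizontal boundary, using contractibility of the leaves. Finally extend over the interior, using contractibility of $v$. The map descends to
$$F:(X',\partial_hX',\partial_vX')\longrightarrow(V,\partial V,R).$$

*Step 3: the degree.* By excision, $H_3(V,\partial V\cup R;\mathbb R)$ has as a basis the fundamental classes of the $Q_j\subset V$. By Lemma 2.2 and (2.4), the classes $\ell_v^*c_j$ form the dual basis.

Compare the functions $\omega_v$ and $\ell_v\tilde F$ on $\tilde X'$. On the horizontal boundary, both equal the type. On a vertical component, all values of both functions are half-spaces whose leaves meet a single $R$-block. By (2.4), these values together have short labels at every $p$.

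The prism cochain (2.5) therefore vanishes on small simplices in $\partial X'$. So $\omega_v^*c_j$ and $F^*\ell_v^*c_j$ define the same class in $H^3(X',\partial X')$. By (6.1), the map $F$ has degree one over every $Q_j\subset V$.

*Step 4: simplicial volume.* Double along the horizontal boundaries. We obtain a map
$$DF:(N',\partial N')\longrightarrow(DV,DR)$$
of degree one over each $DQ_j$. The manifold $N'$ is a Dehn filling of $N_\delta$, so $\|N'\|\le\|N_\delta\|$.

The interior of $DQ_j$ is hyperbolic, of volume $2\operatorname{Vol}(Q_j)$. Its boundary tori are $\pi_1$-injective in $DV$, because $\partial V$ is incompressible and the frontier annuli are essential. Their lifts therefore cut the universal cover $\widetilde{DV}$ into a tree of simply connected spaces.

For each lift $Z$ of some $DQ_j$, define a function $q_Z:\widetilde{DV}\to\mathbb H^3\cup\partial\mathbb H^3$ as follows. Identify the interior of $Z$ with $\mathbb H^3$, preserving orientation. Send each boundary plane of $Z$, and everything beyond it, to the corresponding cusp point. Put
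$$\Theta(x_0,\dots,x_3)=\sum_Z\operatorname{vol}(q_Zx_0,\dots,q_Zx_3),$$
where $\operatorname{vol}$ is the signed volume of the geodesic simplex.

At most one term is nonzero. Indeed, suppose the four points $q_Zx_i$ are distinct, and let $Z'\ne Z$. At most one $x_i$ lies on or beyond the boundary plane of $Z$ that faces $Z'$. The other three have the same image under $q_{Z'}$.

Thus $\Theta$ defines a cocycle on $DV$ with $|\Theta|\le\nu_3$. It vanishes on simplices in $DR$, and it restricts to the usual relative volume cocycle on each $DQ_j$. Evaluating on relative fundamental cycles of $N'$ gives
$$2\sum_{Q_j\subset V}\operatorname{Vol}(Q_j)=\langle(DF)^*\Theta,[N',\partial N']\rangle\le\nu_3\|N'\|\le\nu_3\|N_\delta\|.$$
This proves Proposition 6.1 and completes the proof of the Theorem. ∎
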